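\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\title{\bf Boundedness of subvarieties with few moduli\\ on general projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quote}
{\small{\bf Abstract.} Voisin conjectured that the rational curves on a very general hypersurface of general type have bounded degree. We prove an asymptotically sharp version of this statement for subvarieties of every dimension $k$. Let $X\subset\PP^n$ be very general of large degree $d$, with $n\le(1-\eps)d^k/k!$. Then every $k$-dimensional subvariety of $X$ either has degree less than $k/\eps$ and geometric genus zero, or depends on at least $c_k\eps^3d^{k+1}$ moduli. In particular the images of $\PP^k$ in $X$ have bounded degree. The constant $1/k!$ and the exponent $k+1$ are both optimal.}
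\end{quote}

\section{Introduction}

Let $X\subset\PP^n$ be a very general complex hypersurface of degree $d$. Clemens [C] proved that $X$ carries no rational curve when $d\ge 2n-1$ and $n\ge3$. Ein [E] extended his method to subvarieties of higher dimension, and Voisin [V1] lowered the bound to $2n-2$ for $n\ge4$. In degree $2n-3$ lines appear, and Pacienza [P] showed that for $n\ge6$ no other rational curve does. Building on work of Clemens and Ran [CR], this was extended in [RY] and [CoR] as follows (see also [A], [BP]).

\medskip\noindent
{\bf Theorem (Riedl--Yang, Coskun--Riedl).} {\it If $3n/2\le d\le 2n-3$, every rational curve on $X$ is a line.}
\medskip

Below this range conics appear, and one expects the following [V2, Conjecture 3.9].

\medskip\noindent
{\bf Conjecture (Voisin).} {\it If $d\ge n+2$, the rational curves on $X$ have bounded degree.}
\medskip

The problem has a counterpart in each dimension $k$. Linear spaces of dimension $k$ first appear on $X$ when $n$ is about $d^k/(k+1)!$. The role of $X$ is now played by its variety $F_{k-1}(X)$ of $(k-1)$-planes, whose canonical bundle is $\OO\big(\binom{d+k-1}{k}-n-1\big)$, see [DM]. Just after this bundle stops being ample, $X$ contains images of $\PP^k$ of arbitrarily large degree (Proposition \ref{sharp}). This leads to a question which for $k=1$ is Voisin's conjecture.

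\medskip\noindent
{\bf Question.} {\it Suppose that $n+1<\binom{d+k-1}{k}$. Do the images of morphisms $\PP^k\to X$ have bounded degree?}
\medskip

For $k\ge2$ most of this range consists of Fano hypersurfaces with $d$ much smaller than $n$, and little seems to be known there. Riedl and Yang [RY] showed that $F_1(X)$ has no rational curve if $n\le(d+1)(d+2)/6$. They also deduced from [V3] that a given family of varieties has no finite map to $X$ when $d$ is large with respect to $n$. Beheshti and Riedl [BR] excluded any given family of rational surfaces when $n$ is large and $d$ is sufficiently close to $n$.

We answer the Question positively in asymptotically the whole range, and for a much larger class of sources. Define the {\it number of moduli} $\mu(Y)$ of a complex projective variety $Y$ as the least transcendence degree over $\mathbb Q$ of an algebraically closed field over which $Y$ is defined. From now on, {\it very general} means that the coefficients of the equation of $X$ are algebraically independent over $\mathbb Q$.

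\medskip\noindent
{\bf Theorem.} {\it For every $k\ge1$ there is a constant $C=C(k)$ with the following property. Let $0<\eps<1$, and let $X\subset\PP^n$ be a very general hypersurface of degree $d$, where
$$d\ge C\eps^{-3},\qquad n\le(1-\eps)\frac{d^k}{k!}.$$
Let $Y$ be a projective variety of dimension $k$ with $\mu(Y)\le\eps^3d^{k+1}/C$, and let $f:Y\to X$ be a morphism whose image $Z$ has dimension $k$. If $Z$ spans a $\PP^r$, then
\begin{equation}\label{main}
\deg Z<(1-\eps)(r+1)+\frac{C}{\eps^2d}.
\end{equation}
In particular $\deg Z<k/\eps$ and $\deg Z\le r$, and $Z$ has geometric genus zero.}
\medskip

No assumption is made on the singularities or the canonical class of $Y$, nor on the degree of $f$. For large $d$ the Theorem applies at once to all toric varieties, abelian varieties and Fano manifolds of dimension $k$, and to all $k$-folds defined over $\overline{\mathbb Q}$. Taking $Y=Z$ gives the dichotomy stated in the abstract. The factor $1-\eps$ cannot be replaced by any constant greater than $1$, by Proposition \ref{sharp}. The exponent $k+1$ is optimal too, since a section of $X$ by a $\PP^{k+1}$ has degree $d$ and fewer than $\binom{d+k+1}{k+1}$ moduli.

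The first consequence is a version of the theorems of Pacienza and Riedl--Yang in every dimension. For $k=1$ its constant is the ratio $2/3$ seen above.

\medskip\noindent
{\bf Corollary 1.} {\it Fix $k$ and $0<\alpha<2/(k+2)$. If $d$ is large and $n\le\alpha d^k/k!$, the image of every nonconstant morphism $\PP^k\to X$ is a $k$-plane. The same holds for every $Z$ as in the Theorem with $\eps=1-\alpha$.}
\medskip

The second describes the rational curves on $F_{k-1}(X)$ in asymptotically the whole range where it is of general type. For the variety of lines this takes us from $n\sim d^2/6$ to $n\sim d^2/2$.

\medskip\noindent
{\bf Corollary 2.} {\it Let $X$ be as in the Theorem. A rational curve in $F_{k-1}(X)$ either has Pl\"ucker degree less than $k/\eps$, or parametrizes hyperplanes of a fixed $k$-plane contained in $X$.}
\medskip

Two limitations should be noted. We can take $\eps$ of the order of $d^{-1/3}$, but we do not reach the exact threshold of the Question. Moreover $f$ must be a morphism. Resolving a rational map may create many moduli, so the Theorem does not decide whether $X$ is unirational.

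\section{Preliminaries and sketch of the proof}

As in [C], [E], [V1] and [P], we use the fact that $f$ deforms together with $X$, and we multiply these deformations by sections of a line bundle. In those papers the bundle is $\OO(1)$. Here it will be a small fractional power of $f^*\OO(1)$, which becomes available after composing $f$ with Frobenius. This use of Frobenius is familiar from Hilbert--Kunz theory and from the lim Cohen--Macaulay sequences used in [M]. We also borrow three devices from Diophantine approximation: Siegel's lemma, Gauss's lemma and Liouville's inequality.

\medskip\noindent
{\bf Notation.} $S^d$ is the space of forms of degree $d$ in $n+1$ variables, $N:=\dim S^d$, and $\nu:=d^k/k!$. Constants implied by $O(\cdot)$ depend only on $k$. Varieties are integral.

\subsection{Reduction to positive characteristic}

Until the end of \S4 we work with the following data:
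\begin{itemize}
\item a finite field $\mathbb F$ of characteristic $p>2d$, and an infinite field $L\supset\mathbb F$;
\item a geometrically integral, geometrically normal projective variety $Y_0$ of dimension $k$ over $\mathbb F$, with an effective ample Cartier divisor $A$;
\item a finite morphism $f:Y_L:=Y_0\otimes L\to\PP^n_L$ with $f^*\OO(1)$ numerically equivalent to $A$;
\item a form $F\in S^d_L$ vanishing on $f(Y_L)$, such that $\{F^\tau:\tau\in\operatorname{Der}(L)\}$ has codimension at most $\mu$ in $S^d_L$.
\end{itemize}
Here $F^\tau$ is obtained by applying the derivation $\tau$ to the coefficients of $F$.

\begin{lem}\label{red}
A morphism $Y\to X$ as in the Theorem gives rise to such data, with $\mu=\mu(Y)$ and $\deg f(Y_L)=\deg Z$.
\end{lem}
\begin{proof}
Let $Y$ be defined over an algebraically closed field $E$ of transcendence degree $\mu$. We may assume $Y$ normal. Spread out $f$ and the equation $F$ of $X$ to
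$$f:Y\times B\to\PP^n,\qquad F:B\to S^d,$$
where $B$ is a smooth $E$-variety whose generic point gives the original pair. Take $b\in B(E)$. The pull-backs of $\OO(1)$ by $f_b$ and by the original morphism are algebraically equivalent. So the two morphisms contract the same curves, and their Stein factorizations pass through the same normal variety, which is therefore defined over $E$. Replacing $Y$ by it and spreading out again, we may assume that all members of the family are finite. Let $A$ be a divisor in $|f_b^*\OO(1)|$.

The coefficients of $F$ have transcendence degree at least $N-\mu$ over $E$. After shrinking $B$ and choosing $b$ again, the differential of $F$ has rank at least $N-\mu$ everywhere, and the images of $Y$ form a flat family with geometrically integral fibres. All these properties persist over a finitely generated subring of $E$ in which $(2d)!$ is invertible. Reduce modulo a maximal ideal, with residue field $\mathbb F$, and let $L$ be the function field over $\overline{\mathbb F}$ of the reduction of $B$.
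\end{proof}

Let $q$ run through the powers of $|\mathbb F|$. Let $Y_q$ be a copy of $Y_L$, mapped to $Y_L$ by the base change of the $q$-Frobenius of $Y_0$. The divisor $A$ pulls back to $qA$. Put $K:=\bigcup_qL(Y_q)$.

Write $f$ as a point $x=(x_0,\dots,x_n)\in K^{n+1}$, with $x_0=1$ after renumbering. Let $H$ be the pull-back to $Y_q$ of the corresponding coordinate hyperplane, so that $H\equiv qA$. Let $V^j\subset H^0(jH)\subset K$ be the $L$-span of the monomials of degree $j$ in $x$. We call $(z_0,\dots,z_k)\in(V^j)^{k+1}$ {\it admissible} if the $z_i$ have no common zero as sections of $\OO(jH)$. A general tuple is admissible.

The letters $\lambda$ and $\theta$ always denote positive elements of $\mathbb Z[1/p]$. For large $q$ put
$$U^q_\lambda:=H^0(Y_q,q\lambda A)\subset K,\qquad U_\lambda:=\bigcup_qU^q_\lambda .$$
These spaces increase with $\lambda$. As $q\to\infty$ we have
\begin{align}
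h^0(Y_q,q\lambda A+jH)&\sim(\lambda+j)^kq^kA^k/k! &&(j\ge0),\label{RR}\\
h^i(Y_q,q\lambda A-jH)&=o(q^k) &&(j>\lambda,\ i<k).\label{neg}
\end{align}
The first formula follows from Fujita's vanishing theorem [F] and Riemann--Roch. For the second, duality and Fujita's theorem identify the left side with $\chi(\mathcal H^{-i}(\omega^\bullet)\otimes\OO(jH-q\lambda A))$, where $\omega^\bullet$ is the dualizing complex. For $i<k$ the sheaf $\mathcal H^{-i}(\omega^\bullet)$ is supported on the singular locus.

Our basic invariants are the numbers
$$w_j(\lambda):=\limsup_{q\to\infty}\frac{\dim_LV^jU^q_\lambda}{\dim_LU^q_\lambda},$$
where $V^jU^q_\lambda$ is the span of the products.

\subsection{Heights}

Prime divisors of $Y_L$ define valuations $v$ of $L(Y_L)$. These extend uniquely to $K$, and account for all prime divisors of every $Y_q$. For a polynomial $Q$ over $K$, let $v(Q)$ be the least valuation of a coefficient. We say that $Q$ has {\it height at most $\lambda$} if $aQ$ has coefficients in $U_\lambda$ for some $a\in K^*$.

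\begin{lem}[Gauss]\label{gauss}
If $Q\ne0$ has height at most $\lambda$, so does every factor of $Q$.
\end{lem}
\begin{proof}
Let $Q$ have coefficients in $U_\lambda$, and write $Q=PP'$ with one coefficient of $P'$ equal to $1$. Then $v(P)=v(Q)-v(P')\ge v(Q)$ for every $v$. Since $Y_q$ is normal, $P$ has coefficients in $U_\lambda$.
\end{proof}

\begin{lem}[Liouville]\label{liou}
Let $z\in(V^t)^{k+1}$ be admissible, and let $j\ge0$ satisfy $j+\lambda<t$. Then no nonzero form with coefficients in $V^jU_\lambda$ vanishes at $z$.
\end{lem}
\begin{proof}
Work over $\overline L$, and let $\pi:Y_q\to\PP^k$ be the finite morphism defined by $z$. Such a form defines an effective divisor $\Delta$ on $Y_q\times\PP^k$ which contains the graph of $\pi$, and whose numerical class on the first factor is $(j+\lambda)H$. Choose a point $(u,u')\notin\Delta$ and a line $\ell$ through $\pi(u)$ and $u'$. Let $G$ be the normalization of a component of $\pi^{-1}(\ell)$ through $u$. Then $\Delta$ pulls back to an effective divisor on $G\times\ell$ containing the graph of $\pi|_G$. Intersecting with a general $G\times\{\mathrm{pt}\}$ gives $(j+\lambda)H\cdot G\ge tH\cdot G$, a contradiction.
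\end{proof}

Let $z\in(V^1)^{k+1}$ be admissible and $y\in V^1$. A {\it relation} for $(z,y)$ is a nonzero form $Q\in K[T_0,\dots,T_k,W]$ such that $Q(z,y)=0$.

\begin{lem}\label{uniq}
Let $P,Q$ be relations for $(z,y)$, of degrees $j,j'$ and of heights at most $\lambda,\lambda'$, with $P$ irreducible. If $j\lambda'+j'\lambda<1$, then $P$ divides $Q$. If $2j\lambda<1$ and $j<p$, then $P_W(z,y)\ne0$.
\end{lem}
\begin{proof}
By Lemma \ref{liou}, both $P$ and $Q$ involve $W$. Their resultant with respect to $W$ is a form in $T$ of height at most $j\lambda'+j'\lambda$ which vanishes at $z$. It is zero by the same lemma, so $P$ divides $Q$. For the second assertion, $P_W$ is nonzero and not divisible by $P$, so by the first it is not a relation.
\end{proof}

These lemmas remain valid after any extension of $L$.

\subsection{Twisted derivations and parameter counts}

A derivation $\tau$ of $L$ acts on each $Y_q=Y_0\otimes L$ through the second factor, and hence on $K$. It preserves $U^q_\lambda$, and $\tau x_i\in H^0(2H)$. Let $\mathcal D^q_\lambda$ be the $L$-span of the derivations $u\tau$ with $u\in U^q_\lambda$. For $D\in\mathcal D^q_\lambda$ we have
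\begin{equation}\label{der}
D(U^q_{\lambda'})\subset U^q_{\lambda+\lambda'},\qquad D(V^1)\subset H^0(Y_q,q\lambda A+2H).
\end{equation}
Differentiating $F(x)=0$ gives
\begin{equation}\label{chain}
F^D(x)=-\sum_i\partial_iF(x)\,Dx_i .
\end{equation}

\begin{lem}\label{rank}
If $F^D(x)=0$ for all $D$ in a subspace of codimension at most $\gamma$ of $\mathcal D^q_\lambda$, then
$$\dim V^dU^q_\lambda\le\mu\dim U^q_\lambda+\gamma .$$
\end{lem}
\begin{proof}
The elements $F^\tau(x)$ form a subspace $V'\subset V^d$ of codimension at most $\mu$, and the image of the linear map $D\mapsto F^D(x)$ is $V'U^q_\lambda$.
\end{proof}

The next lemma holds in any characteristic.

\begin{lem}\label{param}
Let $\Gamma\subset\PP^{k+1}$ be an integral hypersurface of degree $\delta$ over an algebraically closed field, with normalization $\tilde\Gamma$. Let $\sigma_0,\dots,\sigma_r\in H^0(\tilde\Gamma,\OO(1))$. Then $\Gamma$ and the $\sigma_i$ are defined over an algebraically closed subfield whose transcendence degree over the prime field is less than
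$$\binom{\delta+k+1}{k+1}+(r+1)(\delta+k).$$
\end{lem}
\begin{proof}
Both $\tilde\Gamma$ and a basis of $H^0(\tilde\Gamma,\OO(1))$ are defined over the algebraic closure of the field generated by the ratios of the coefficients of $\Gamma$. The complete linear system maps $\tilde\Gamma$ onto a nondegenerate $k$-fold of degree at most $\delta$, so the basis has at most $\delta+k$ elements. Adjoin the coordinates of the $\sigma_i$ in this basis.
\end{proof}

\subsection{The strategy of the proof}

If $f(Y_L)$ has small degree $\delta$, then $w_d(\lambda)$ is about $\delta\nu$ for small $\lambda$. The proof reverses this implication in two steps. In \S3 we differentiate the linear relations among the $x_i$ to bound $w_d$ from above in terms of $nw_1$. A lower bound of Castelnuovo type goes the other way, and comparing the two gives:

\medskip\noindent
{\bf Proposition A.} {\it Suppose that $n\le(1-\eps)\nu$ and that $\eps^2d$ exceeds a suitable constant depending on $k$. Put $M:=2^k+4(k+\mu/\nu)/\eps$. Then $w_d(\lambda_0)\le M\nu$ for some $\lambda_0=O(1/(\eps^2d))$.}
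\medskip

In \S4 we deduce from such a bound that $x$ lies on a $k$-dimensional variety over $K$, of degree $O(M)$ and of small height. Differentiating its Chow form, we show that this height is at most half of itself. The variety is therefore defined over $L$, and we obtain:

\medskip\noindent
{\bf Proposition B.} {\it There is a constant $c=c(k)>0$ with the following property. Suppose that $n\le\nu$, $1\le M\le cd$ and $\mu\le M\nu$, and that $w_d(\lambda_0)\le M\nu$ for some $\lambda_0\le c/M$. Then $\deg f(Y_L)=O(M)$.}
\medskip

Once the degree is known to be small compared with $d$, a count of parameters in \S5 finishes the proof.

\section{Growth of the spaces $V^jU_\lambda$}

\subsection{Lower bounds}

\begin{lem}\label{low}
If $\lambda<1$, then $w_d(\lambda)\ge\nu\,(w_1(\lambda)-k)$.
\end{lem}
\begin{proof}
Take general $z_0,\dots,z_k\in V^1$, defining $\pi:Y_q\to\PP^k$. The fibre $\Sigma=\{z_1=\dots=z_k=0\}$ lies in the smooth locus. Hence $\pi$ is flat along $\Sigma$, and the Koszul complex resolves $\mathcal I_\Sigma$. By (\ref{neg}),
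$$h^0(\mathcal I_\Sigma(q\lambda A+H))\le\sum_{i=1}^k\binom ki h^{i-1}\big(q\lambda A-(i-1)H\big)=k\dim U^q_\lambda+o(q^k).$$
So $V^1U^q_\lambda$ contains at least $\dim V^1U^q_\lambda-k\dim U^q_\lambda-o(q^k)$ elements whose restrictions to $\Sigma$ are linearly independent. The sheaf $\pi_*\OO(q\lambda A+H)$ is free at the point $\pi(\Sigma)$, so these elements are independent over the function field of $\PP^k$. Their products with the $\binom{d+k-1}{k}\ge\nu$ monomials of degree $d-1$ in $z$ are then independent over $L$, and they lie in $V^dU^q_\lambda$.
\end{proof}

The second bound will produce relations of low degree in \S4.

\begin{lem}\label{siegel}
Suppose that $\lambda<1$, $M\ge1$ and $w_d(\lambda)\le M\nu$. Put $j:=\lceil2\cdot4^k(k+1)!\,M\rceil$. If $j\le d$, then
$$2w_j(\lambda)<\binom{j+k+1}{k+1}.$$
In particular every pair $(z,y)$ has a relation of degree $j$ and height at most $\lambda$.
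\end{lem}
\begin{proof}
Let $t:=\lfloor(d+1)/(j+1)\rfloor\ge d/(4j)$, and let $z\in(V^1)^{k+1}$ be admissible. Evaluate at $(z_0^{j+1},\dots,z_k^{j+1})$ the forms of degree $t-1$ with coefficients in $V^jU^q_\lambda$. By Lemma \ref{liou} this evaluation is injective. Its values lie in $V^dU^q_\lambda$, because $(t-1)(j+1)+j\le d$ and $1\in V^1$. Hence $w_d(\lambda)\ge t^kw_j(\lambda)/k!$, and
$$2w_j(\lambda)\le2M(4j)^k\le\frac{j^{k+1}}{(k+1)!}<\binom{j+k+1}{k+1}.$$
For large $q$, the forms of degree $j$ in $(T,W)$ with coefficients in $U^q_\lambda$ therefore span a space of larger dimension than $V^jU^q_\lambda$, in which their values at $(z,y)$ lie.
\end{proof}

\subsection{An upper bound}

\begin{lem}\label{up}
Let $\lambda<1$ and $\lambda^+:=(1+\theta)\lambda$. Then
$$w_d(\lambda)\le\mu+(1+\theta)^k\left(n+1+\Big(\frac3{\theta\lambda}\Big)^k\right)w_1(\lambda^+).$$
\end{lem}
\begin{proof}
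Consider the vectors $b\in(U^q_{\theta\lambda})^{n+1}$ with $\sum b_ix_i=0$. Choose among them a basis $\mathcal B$ of their $K$-span, and complete it to a basis of $K^{n+1}$ by coordinate vectors $e_i$, $i\in I$. No nonzero $b$ is supported on $I$, so
$$|I|\dim U^q_{\theta\lambda}\le\dim V^1U^q_{\theta\lambda}\le\dim V^1U^q_{\lambda^+}.$$
For $b\in\mathcal B$ and $D\in\mathcal D^q_\lambda$ we have
$$\sum b_iDx_i=-\sum x_iDb_i\in V^1U^q_{\lambda^+}.$$
Require that this element vanish for every $b\in\mathcal B$, and that $Dx_i=0$ for $i\in I$. By (\ref{der}) this imposes at most
$$\left(n+1+\frac{h^0(q\lambda A+2H)}{\dim U^q_{\theta\lambda}}\right)\dim V^1U^q_{\lambda^+}$$
linear conditions on $D$. They force $Dx_i=0$ for all $i$, hence $F^D(x)=0$ by (\ref{chain}). Apply Lemma \ref{rank}, divide by $\dim U^q_\lambda$, and use (\ref{RR}).
\end{proof}

\subsection{Proof of Proposition A}

Choose $\theta$ between $\eps/(8k)$ and $\eps/(4k)$, so that $(1+\theta)^k\le1+\eps/2$. With $a:=384\,k\cdot k!$, choose $\lambda_0$ between $a/(\eps^2d)$ and $2a/(\eps^2d)$. For $\lambda\ge\lambda_0$ we have $(3/(\theta\lambda))^k\le\eps\nu/16$. Since $\eps^2d$ is large, also $\lambda_0<1$ and $1\le\eps\nu/16$. As $(1+\eps/2)(1-7\eps/8)\le1-\eps/4$, Lemma \ref{up} gives
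\begin{equation}\label{rec}
w_d(\lambda)\le\mu+(1-\eps/4)\,\nu\,w_1(\lambda^+)\qquad(\lambda_0\le\lambda<1).
\end{equation}
Together with Lemma \ref{low}, this yields in the same range
$$w_1(\lambda)\le k+\mu/\nu+(1-\eps/4)\,w_1(\lambda^+).$$
Thus $w_1(\lambda^+)\le M$ implies $w_1(\lambda)\le M$. For $\lambda\ge1$ we have $w_1(\lambda)\le2^k\le M$ by (\ref{RR}). By descending induction, $w_1((1+\theta)^i\lambda_0)\le M$ for all $i\ge0$. Now (\ref{rec}) gives $w_d(\lambda_0)\le M\nu$.\hfill$\Box$

\section{A variety of small height through $x$}

We assume the hypotheses of Proposition B, and let $j=O(M)$ be the integer of Lemma \ref{siegel}. For small $c$ we have $j\le d$, hence $2j<p$, and $6j\lambda_0<1$.

By Lemmas \ref{siegel}, \ref{gauss} and \ref{uniq}, every pair $(z,y)$ has an irreducible relation $P_{z,y}$ of degree at most $j$ and height at most $\lambda_0$. It is unique up to a scalar, and its derivative in $W$ does not vanish at $(z,y)$.

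Choose a pair $(z,y_0)$ for which the degree $\delta$ of this relation is maximal. A general element of $GL_{k+2}(L)$, applied to the pair, keeps $z$ admissible and preserves the degree, height and irreducibility of the relation. So we may assume that $W^\delta$ occurs in $P_{z,y_0}$. We fix this $z$ and write $P_y:=P_{z,y}$. By the implicit function theorem, for each $y\in V^1$ there is a unique power series
$$\phi_y\in K[[T-z]]\quad\text{with}\quad P_y(T,\phi_y)=0,\quad\phi_y(z)=y.$$

\subsection{Compatibility of the relations}

The hypersurfaces $P_y=0$ turn out to be projections of a single variety.

\begin{lem}\label{lin}
The map $y\mapsto\phi_y$ is $L$-linear.
\end{lem}
\begin{proof}
Since $\phi_0=0$ and $p>2$, it suffices to show that $s\mapsto\phi_{y+sy'}$ is affine on $L$ for all $y,y'\in V^1$.

Let $s$ be an indeterminate. Consider the polynomials $Q(s,T,W)$ with coefficients in $U^q_{\lambda_0}$, of degree at most $j$ in $s$ and homogeneous of degree $j$ in $(T,W)$. Then $Q(s,z,y+sy')$ has degree at most $2j$ in $s$, with coefficients in $V^jU^q_{\lambda_0}$. By Lemma \ref{siegel},
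$$(2j+1)\,w_j(\lambda_0)<(j+1)\binom{j+k+1}{k+1},$$
so for large $q$ there is a nonzero $Q$ with
\begin{equation}\label{pencil}
Q(s,z,y+sy')=0.
\end{equation}
By Lemma \ref{gauss} we may take $Q$ irreducible, with both degrees at most $j$. It is then an irreducible relation over $K(s)$. Lemma \ref{uniq}, applied over $L(s)$, gives $Q_W(s,z,y+sy')\ne0$.

Differentiating (\ref{pencil}) twice in $s$ shows that
$$R:=Q_{ss}Q_W^2-2Q_{sW}Q_sQ_W+Q_{WW}Q_s^2$$
vanishes at $(s,z,y+sy')$. It is homogeneous of degree at most $3j$ in $(T,W)$, and has height at most $3\lambda_0$. Since $6j\lambda_0<1$, Lemma \ref{uniq} shows that $Q$ divides $R$.

Choose $s_0\in L$ with $Q_W(s_0,z,y+s_0y')\ne0$. Let $\psi\in K[[s-s_0,T-z]]$ be the root of $Q$ with constant term $y+s_0y'$; then $\psi(s,z)=y+sy'$. Implicit differentiation gives $Q_W^3\psi_{ss}=-R(s,T,\psi)=0$. Hence $\psi\equiv\bar\psi$ modulo $(s-s_0)^p$, where $\bar\psi$ is the part of $\psi$ of degree at most $1$ in $s-s_0$. Now $Q(s,T,\bar\psi)$ is a polynomial in $s$ of degree at most $2j<p$ which is divisible by $(s-s_0)^p$. So it is zero.

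Finally specialize $s$ to any element of $L$. As $Q$ is irreducible and involves $W$, it specializes to a nonzero form. One of the irreducible factors of this form has $\bar\psi(s,T)$ as a root. That factor vanishes at $(z,y+sy')$, and has degree at most $j$ and height at most $\lambda_0$. So it is $P_{y+sy'}$, and $\phi_{y+sy'}=\bar\psi(s,T)$.
\end{proof}

\subsection{The Chow form}

Put $\phi_i:=\phi_{x_i}$ and $\phi:=(\phi_0,\dots,\phi_n)$, so that $\phi(z)=x$. The field $\mathcal K:=K(T)(\phi_0,\dots,\phi_n)$ is finite and separable over $K(T)$, because $j<p$. It contains $\phi_{y_0}$, so its degree is at least $\delta$. For general $y$, Lemma \ref{lin} shows that $\phi_y$ is a primitive element. Then
$$\delta\le[\mathcal K:K(T)]=\deg_WP_y\le\deg P_y\le\delta .$$
Hence $P_y$ can be taken monic of degree $\delta$ in $W$, and $\phi_y$ is integral over $K[T]$. By linearity every $\phi_i$ is integral over $K[T]$. With new variables $\xi=(\xi_0,\dots,\xi_n)$, define
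$$\Phi(\xi,T,W):=\operatorname{Nm}_{\mathcal K/K(T)}\Big(W-\sum\xi_i\phi_i\Big)\in K[\xi,T,W].$$
For general $\beta\in L^{n+1}$ and $y=\sum\beta_ix_i$ we have $\Phi(\beta,T,W)=P_y$. It follows that $\Phi$ is homogeneous of degree $\delta$ in $(T,W)$, and that
\begin{equation}\label{chow}
\Phi\Big(\xi,T,\sum\xi_i\phi_i\Big)=0,\qquad\Phi_W\Big(\xi,z,\sum\xi_ix_i\Big)\ne0.
\end{equation}
We fix such a general $\beta$, and write $P:=P_y$.

\begin{lem}\label{form}
\begin{itemize}
\item[(i)] $\Phi$ has height at most $\lambda$ if and only if $P$ does.
\item[(ii)] For $a\in K^*$, the coefficients of $a\Phi$ generate a field of transcendence degree $O(M\nu)$ over $\mathbb F_p$.
\item[(iii)] If $\Phi$ has height at most $\lambda$ and $d\lambda<1$, then $F(\phi)=0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) It is enough to see that $v(P)=v(\Phi)$ for every $v$. For all but finitely many $v$, the nonzero coefficients of $\Phi$ are units. Then $v(P)=0=v(\Phi)$, as $P$ is monic. For each of the remaining $v$, the equality holds for all $\beta$ outside a proper closed subset, since $v$ is trivial on $L$.

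(ii) The hypersurface $\Gamma=\{P=0\}$ is irreducible over $K$ and has the smooth $K$-point $(z,y)$. So it is geometrically integral. Differentiating the first equation of (\ref{chow}) in $\xi_i$ gives
$$\phi_i=-(\Phi_{\xi_i}/\Phi_W)(\beta,T,\phi_y).$$
Thus $\phi_i$ is a homogeneous element of degree $1$ in the fraction field of $K[T,W]/(P)$. Being integral, it is a section of $\OO(1)$ on the normalization of $\Gamma_{\overline K}$. By Lemma \ref{param} the transcendence degree is at most $\binom{\delta+k+1}{k+1}+(n+1)(\delta+k)$. This is $O(M\nu)$, because $\delta\le j\le d$, $j=O(M)$ and $n\le\nu$.

(iii) Let $G:=\operatorname{Nm}(F(\phi))$. Since $F(\phi)$ is integral and homogeneous, $G$ is a form in $K[T]$. The series $F(\phi)$ takes the value $F(x)=0$ at $z$, so its characteristic equation shows that $G(z)=0$.

Extend $v$ to $K(T)$ as the least valuation of the coefficients, and then to an algebraic closure. Let $\sigma$ run through the embeddings of $\mathcal K$ over $K(T)$. Then
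$$v(\Phi)=\sum_\sigma\min\{0,v(\sigma\phi_0),\dots,v(\sigma\phi_n)\}.$$
As $F$ has coefficients in $L$, we get $v(G)\ge d\,v(\Phi)$ for every $v$. Hence $G$ has height at most $d\lambda<1$, and $G=0$ by Lemma \ref{liou}.
\end{proof}

\subsection{Proof of Proposition B}

Let $h$ be the infimum of the $\lambda$ such that $\Phi$ has height at most $\lambda$. By Lemma \ref{form}(i), $\lambda_0$ is one of them. We claim that $h=0$.

Suppose that $h>0$. Choose $\lambda\le\lambda_0$ with $\lambda<2h$, and $a\in K^*$ such that $a\Phi$ has coefficients in $U_\lambda$. We first show that
\begin{equation}\label{again}
w_d(\lambda)=O(M\nu).
\end{equation}

The field generated by the coefficients of $a\Phi$ is finitely generated over the perfect field $\mathbb F_p$. So its module of differentials has dimension equal to its transcendence degree. By Lemma \ref{form}(ii) we can select $O(M\nu)$ coefficients such that a derivation killing them kills all the others. A derivation $D\in\mathcal D^q_\lambda$ sends each coefficient into $U^q_{2\lambda}$. Therefore the $D$ which kill all coefficients of $a\Phi$ form a subspace $\mathcal D'$ of codimension $O(M\nu)\dim U^q_\lambda$, for large $q$. As $\Phi$ is monic, they kill $a$ and the coefficients of $\Phi$. There are now two cases.

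Suppose that $d\lambda<1$, so that $F(\phi)=0$. Extend $D\in\mathcal D'$ to $K(T)$ by $DT_i=0$, and then to the separable extension $\mathcal K$. Applying $D$ to the first equation of (\ref{chow}) gives $D\phi_i=0$ for all $i$. Applying it to $F(\phi)=0$ then gives $F^D(\phi)=0$. Evaluating at $T=z$, we find $F^D(x)=0$.

Suppose that $d\lambda\ge1$. Impose on $D\in\mathcal D'$ the further conditions $Dz_0=\dots=Dz_k=0$. By (\ref{der}) and (\ref{RR}), their number is at most
$$(k+1)\,h^0(q\lambda A+2H)\le\big((k+1)(3d)^k+o(1)\big)\dim U^q_\lambda .$$
Applying such a $D$ to $\Phi(\xi,z,\sum\xi_ix_i)=0$ and using (\ref{chow}), we get $Dx_i=0$ for all $i$. So $F^D(x)=0$ by (\ref{chain}).

In both cases Lemma \ref{rank} gives (\ref{again}). Now choose $\lambda'$ between $\lambda/3$ and $\lambda/2$. Since $U^q_{\lambda'}\subset U^q_\lambda$, we have $w_d(\lambda')\le3^kw_d(\lambda)=O(M\nu)$. For small $c$, Lemma \ref{siegel} applies and gives a relation $Q$ for $(z,y)$, of degree $j'=O(M)$ and height at most $\lambda'$. Moreover $\delta\lambda'+j'\lambda_0=O(M\lambda_0)<1$, so $P$ divides $Q$ by Lemma \ref{uniq}. By Lemmas \ref{gauss} and \ref{form}(i), $\Phi$ has height at most $\lambda'\le\lambda/2<h$. This contradiction proves the claim.

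Let $g$ be a coefficient of the monic polynomial $\Phi$, and $\Delta$ its polar divisor on $Y_q$. The ratio $(\Delta\cdot H^{k-1})/H^k$ does not depend on $q$, for $q$ large. For arbitrarily small $\lambda$ the function $g$ is a quotient of two elements of $U_\lambda$, so this ratio is at most $\lambda$. Hence $\Delta=0$ and $g\in L$.

It follows that for every $y\in V^1$ the function $y/z_0$ has degree at most $\delta<p$ over $L(z_1/z_0,\dots,z_k/z_0)$. By the primitive element theorem, the finite linear projection $f(Y_L)\to\PP^k$ defined by $z$ has degree at most $\delta$. Thus $\deg f(Y_L)\le\delta=O(M)$.\hfill$\Box$

\section{Conclusion}

\subsection{Proof of the Theorem and its corollaries}

\noindent{\it Proof of the Theorem.}
Apply Lemma \ref{red} and Proposition A. The hypotheses give $M=O(\eps^2d/C)$ and $M\lambda_0=O(1/C)$. For large $C$, Proposition B applies, and $e:=\deg Z$ satisfies
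\begin{equation}\label{crude}
e=O(\eps^2d/C).
\end{equation}
In particular $e\le d$.

We return to $\mathbb C$. A general projection maps $Z$ finitely and birationally onto a hypersurface of degree $e$ in $\PP^{k+1}$. The Hilbert function of $Z$ therefore satisfies
$$h_Z(d)\ge\sum_{i=0}^{e-1}\binom{d-i+k}{k}\ge e\nu\Big(1-\frac{ke}d\Big).$$
The span of $Z$ is a graph over $r+1$ of the coordinates, given by $(r+1)(n-r)$ parameters, and $r+1\le e+k$. Apply Lemma \ref{param} to these $r+1$ coordinates. It shows that $Z$ is defined over a field of transcendence degree $t\le(r+1)n+O(e^{k+1})$. Over this field, $F$ lies in a linear subspace of $S^d$ of codimension $h_Z(d)$. Since the coefficients of $F$ are algebraically independent, $h_Z(d)\le t$. Dividing by $\nu$, we obtain
\begin{equation}\label{count}
e\le(1-\eps)(r+1)+O(e^2/d).
\end{equation}
By (\ref{crude}) the error term is at most $\eps e/2$ for large $C$. With $r+1\le e+k$ this gives $e\le2k/\eps$. The error term is then $O(1/(\eps^2d))$, which proves (\ref{main}).

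The last term of (\ref{main}) is at most $\eps$. Hence $e<r+1$, and $\eps e<(1-\eps)k+\eps\le k$. Finally, by Harris's bound [H], a nondegenerate $k$-fold in $\PP^r$ of positive geometric genus has $r>k$ and degree at least $k(r-k)+2\ge r+1$. So $Z$ has geometric genus zero.\hfill$\Box$

\medskip\noindent{\it Proof of Corollary 1.}
With $\eps=1-\alpha$ and $r+1\le e+k$, inequality (\ref{main}) gives $(1-\alpha)e<\alpha k+o(1)$ as $d\to\infty$. Since $\alpha k<2(1-\alpha)$, we get $e=1$. A nonconstant morphism from $\PP^k$ is finite, so this applies to it.\hfill$\Box$

\medskip\noindent{\it Proof of Corollary 2.}
For $k=1$ this is the Theorem, so let $k\ge2$. Let $B\subset F_{k-1}(X)$ be a rational curve, and $Y$ the universal $(k-1)$-plane over its normalization. Vector bundles on $\PP^1$ split, so $\mu(Y)=0$. The image $Z$ of $f:Y\to X$ has dimension $k$, and $\deg B=\deg f\cdot\deg Z$. If $f$ is birational, the Theorem gives $\deg B<k/\eps$.

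Otherwise a general point $u\in Z$ lies on two distinct members of $B$. Both lie in the tangent $k$-plane at $u$, so they meet along a $\PP^{k-2}$. Such triples form a $k$-dimensional family, with fibres of dimension at most $k-2$ over $B\times B$. Hence any two members of $B$ meet along a $\PP^{k-2}$. They must then all contain one $\PP^{k-2}$, or all lie in one $\PP^k$. The first case is impossible because $u$ is general, so $Z$ is a $k$-plane.\hfill$\Box$

\subsection{Sharpness of the range}

\begin{prop}\label{sharp}
Let $d\ge3$ and $n\ge\binom{d+k-1}{k}+k-1$. Then a general hypersurface of degree $d$ in $\PP^n$ contains images of $\PP^k$ of arbitrarily large degree.
\end{prop}
\begin{proof}
For $k\ge2$ the hypothesis gives $(k-1)(n-k+2)\ge\binom{d+k-2}{k-2}$, so $X$ contains a $(k-2)$-plane $\Pi$ by [DM]. For $k=1$ take $\Pi=\emptyset$. We may assume that $X$ is general among the hypersurfaces containing $\Pi$.

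The $(k-1)$-planes of $X$ through $\Pi$ then form a general complete intersection $B\subset\PP^{n-k+1}$. It has $\binom{d+k-2}{k-1}$ equations, whose degrees add up to $\binom{d+k-1}{k}\le n-k+1$. So $B$ is a Fano manifold, of dimension at least $\binom{d+k-2}{k}\ge2$. By [KMM] it is rationally connected, and therefore contains rational curves of arbitrarily large degree $e$. If $\gamma$ parametrizes such a curve birationally, then
$$(u_0:\dots:u_k)\longmapsto\big(u_0^e:\dots:u_{k-2}^e:\gamma(u_{k-1},u_k)\big)$$
is a morphism from $\PP^k$ onto the cone over it with vertex $\Pi$. This cone lies in $X$ and has degree $e$.
\end{proof}

\begin{rmk}
The field $\mathbb Q$ may be replaced throughout by any countable subfield of $\mathbb C$. The conclusion of the Theorem therefore holds for any fixed projective variety $Y$ of dimension $k$, with no condition on its moduli, provided that $X$ is very general with respect to a field of definition of $Y$.
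\end{rmk}

\end{document}
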